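# Wasserstein contraction self-improves from $W_1$ to $W_\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a diffusion whose Bakry–Émery curvature is bounded below by an arbitrary constant. We prove that exponential contraction in $W_1$ implies exponential contraction in every $W_p$, including $W_\infty$. The constants are dimension-free, reversibility is not needed, and the rate is unchanged for every finite $p$. Consequently, a drift that is dissipative only at large distances gives $W_\infty$ contraction at every temperature. This solves an open problem of F.-Y. Wang. The results follow from a theorem on Markov kernels that also covers kinetic Langevin dynamics.

## 1. Introduction

For a Markov kernel $Q$ on a metric space, write $Q_x=Q(x,\cdot)$ and
$$k_p(Q)=\sup_{x\ne y}\frac{W_p(Q_x,Q_y)}{d(x,y)},\qquad 1\le p\le\infty .$$
Then $W_p(\mu Q,\nu Q)\le k_p(Q)W_p(\mu,\nu)$ for all $\mu,\nu$. The coefficient $k_p$ is submultiplicative in $Q$ and nondecreasing in $p$. A semigroup is *$W_p$-contractive* if $k_p(P_t)\le Ce^{-\lambda t}$ for some $C,\lambda>0$.

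### 1.1 Previous results

For the diffusion generated by $\Delta+Z$, contraction with $C=1$ is equivalent to $\mathrm{Ric}-\nabla Z\ge\lambda$, whatever the value of $p$ [RS, W2]. The difficult case is curvature that is negative somewhere. The model problem is $dX_t=Z(X_t)dt+\sqrt2\,dB_t$ on $\mathbb R^d$ with
$$\langle Z(x)-Z(y),x-y\rangle\le\begin{cases}K|x-y|^2,&|x-y|<R,\\ -\kappa|x-y|^2,&|x-y|\ge R,\end{cases}\tag{E}$$
where $K,R\ge0$ and $\kappa>0$.

* Eberle [E] proved that (E) implies $W_1$ contraction, with dimension-free constants. Schuh [S] proved a kinetic analogue.
* For $1<p<\infty$, Luo and J. Wang [LuoW] bounded the $W_p$ distance by $Ce^{-\lambda t/p}(|x-y|+|x-y|^{1/p})$. This is not a contraction.
* F.-Y. Wang [W3] proved contraction in all $W_p$ for ultracontractive semigroups with curvature bounded below. On $\mathbb R^d$ this excludes Lipschitz drifts. **He left open whether (E), or curvature uniformly positive outside a compact set, implies contraction in all $W_p$ with constants independent of $p$.**
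* Monmarché [M1] obtained finite $p$ for drifts contracting outside a ball, above a temperature that grows with $p$. In [M2] he determined limits of synchronous coupling and suggested that $W_2$ contraction could fail at low temperature. Lu and Y. Wang [LuW] also record the case $p>1$ as open.
* Wu [Wu] gave sufficient conditions for $p\le2$, using differential Lyapunov functions and infinitesimal couplings. The preprint [P] proves $W_2$ contraction for reflected gradient dynamics, with a dimension-dependent constant.

### 1.2 New results

Let $N$ be a standard normal variable, with density $\varphi$ and distribution function $\Phi$. Put
$$I=\varphi\circ\Phi^{-1},\qquad \Theta_\delta(m)=\Phi(\Phi^{-1}(m)+\delta),\qquad A^r=\{d(\cdot,A)<r\}.$$
A probability measure $\mu$ satisfies the Gaussian isoperimetric inequality $\mathrm{Iso}(\beta)$ if $\mu(A^r)\ge\Theta_{r/\beta}(\mu(A))$ for all Borel $A$ and $r>0$. This implies the log-Sobolev and Talagrand inequalities (Lemma 5).

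**Theorem 1.** *Let $M$ be a complete connected Riemannian manifold with empty or convex boundary. Let $P_t$ be the (Neumann) semigroup of $\Delta+Z$, where $Z$ is $C^1$ and $\mathrm{Ric}-\nabla Z\ge-K$ for some $K>0$. Suppose $k_1(P_t)\le C_0e^{-\lambda t}$ for all $t$, with $\lambda>0$. Then:*

* *(A) $k_p(P_t)\le Ce^{-\lambda_\infty t}$ for all $p\in[1,\infty]$, with $\lambda_\infty>0$.*
* *(B) $k_p(P_t)\le C_pe^{-\lambda t}$ for all $p<\infty$, with the same $\lambda$.*
* *(C) Every $P_t(x,\cdot)$, and the unique invariant probability measure, satisfies $\mathrm{Iso}(\beta)$.*

*The constants depend only on $K,C_0,\lambda$, and $C_p$ also on $p$. The hypotheses hold whenever $\mathrm{Ric}-\nabla Z$ is uniformly positive outside a compact set.*

Thus, under a lower curvature bound, contraction in any given $W_p$ holds if and only if some $P_T$ strictly contracts the Lipschitz seminorm.

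Under (E) we obtain explicit constants, and the reflection-coupling rate survives even at $p=\infty$.

**Theorem 2.** *Let $Z$ be continuous on $\mathbb R^d$ and satisfy (E). Put $\Lambda=(K+\kappa)R^2$ and $\chi=1+K/\kappa$. For a universal constant $c$, set*
$$\lambda=\kappa e^{-\Lambda/8},\qquad C=\exp\big(c(\Lambda+\chi\log 2\chi)\big).$$
*Then*
$$W_p(\mu P_t,\nu P_t)\le Ce^{-\lambda t}\,W_p(\mu,\nu)\qquad\text{for all }p\in[1,\infty],\ t\ge0,\ \mu,\nu .$$
*Every $P_t(x,\cdot)$, and the invariant measure, satisfies $\mathrm{Iso}(C/\sqrt{K+\kappa})$.*

Theorems 1 and 2 answer both parts of Wang's question positively.

To state the general theorem, let $(E,d)$ be a complete separable geodesic space and define
$$\tau(Q)=\sup_{d(x,y)\le1}\ \sup_{|f|\le1}|Qf(x)-Qf(y)|,\qquad \ell(Q)=\sup_{f:E\to(0,1)}\mathrm{Lip}\big(\Phi^{-1}(Qf)\big),$$
with $f$ Borel. Call a kernel $P$ **$(a,b)$-regular** if $\ell(P)\le a$ and every $P_x$ satisfies $\mathrm{Iso}(b)$.

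Regularity is a one-step condition and involves no stability. For example, $P_x=\mathcal N(F(x),\sigma^2\mathrm{Id})$ is $(\mathrm{Lip}(F)/\sigma,\sigma)$-regular for every Lipschitz map $F$.

**Theorem 3.** *For an $(a,b)$-regular kernel $P$, the following are equivalent:*

1. *$\tau(P^n)$ decays exponentially;*
2. *$k_p(P^n)<1$ for some $n$ and some $p\in[1,\infty]$;*
3. *$k_\infty(P^n)$ decays exponentially.*

*More precisely, let $0<\rho<1$ and suppose that*
$$\tau(P^n)\le C_0\rho^n\ \text{ for all }n,\qquad\text{or}\qquad k_1(P^n)\le C_0\rho^n\ \text{ for all }n.\tag{1}$$
*Then, with constants depending only on $a,b,C_0,\rho$ (and $C_p$ also on $p$):*

* *(A) $k_\infty(P^n)+\ell(P^n)\le C\rho_\infty^n$ for $n\ge1$, with $\rho_\infty<1$.*
* *(B) $k_p(P^n)\le C_p\rho^n$ for all $p<\infty$.*
* *(C) Every $P^n_x$, and the unique invariant probability measure, satisfies $\mathrm{Iso}(\beta)$.*

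**Corollary 4.**

*(i) Let $dX=V\,dt$, $dV=F(X,V)dt+\sigma\,dB$, with $F$ Lipschitz and $\sigma>0$. Then $W_1$ contraction implies (A) and (B) of Theorem 1, and $\mathrm{Iso}(\beta)$ for the invariant measure. The constants are dimension-free.*

*(ii) Let $dX=Z(X)dt+\sigma(X)dB$ on $\mathbb R^d$ have smooth, globally Lipschitz coefficients, with $\sigma\sigma^\top$ bounded and uniformly positive definite. Then $W_1$ contraction implies $W_p$ contraction for every $p<\infty$.*

By [S, §2.4], part (i) applies to $F=-Ax+g(x)-\gamma v$ and $\sigma=\sqrt{2\gamma}$ under these conditions: $A$ is symmetric with $A\succeq\kappa\,\mathrm{Id}\succ0$, $\langle g(x)-g(y),x-y\rangle\le0$ for $|x-y|\ge R$, and $\kappa\gamma^2>2\,\mathrm{Lip}(g)^2$. This includes multi-well and non-gradient forces. For the systems in part (ii), the $W_1$ criteria of [Wu] now certify $W_2$ contraction as well.

Section 6 shows that some regularity is necessary, and that Theorem 3(B) fails for $p=\infty$.

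**Method.** We do not construct a contracting coupling of trajectories. Instead we study the derivative of $P^n_x$ in $x$.

1. Interpolation shows that it decays in $L^2$. This gives a uniform Poincaré inequality and $W_2$ contraction.
2. An entropy argument upgrades this to exponential decay of $\ell(P^n)$.
3. That decay gives uniform Gaussian isoperimetry, and Strassen's theorem gives the $W_\infty$ bound.

## 2. Preliminaries

Write $|\nabla f|(x)=\limsup_{y\to x}|f(y)-f(x)|/d(x,y)$. Since $E$ is geodesic, $\mathrm{Lip}(f)=\sup|\nabla f|$. Relative entropy is denoted $H(\cdot|\cdot)$, and $p,q$ are always conjugate exponents. By density in $L^1(Q_x+Q_y)$, it suffices in the definition of $\ell(Q)$ to take Lipschitz $f$ with values in a compact subinterval of $(0,1)$.

We use **Kuwada's duality** ([K]; see [W3, Proposition 3.1]). For $1<p\le\infty$, the bound $k_p(Q)\le C$ holds if and only if
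$$|\nabla Qf|\le C\,(Q|\nabla f|^q)^{1/q}\quad\text{for all bounded Lipschitz }f .$$

The next two lemmas collect essentially known facts; see [BL, BGL].

**Lemma 5.** *Let $\mu$ satisfy $\mathrm{Iso}(b)$ and let $f$ be bounded and Lipschitz.*

* *(a) $\|f-\mu f\|_{L^q(\mu)}\le c_qb\,\|\nabla f\|_{L^q(\mu)}$ for $1\le q<\infty$.*
* *(b) $I(\mu f)\le\mu I(f)+b\,\mu|\nabla f|$ if $0\le f\le1$.*
* *(c) $\mathrm{Ent}_\mu(f^2)\le2b^2\mu|\nabla f|^2$, and $W_2(\nu,\mu)^2\le2b^2H(\nu|\mu)$ for all $\nu$.*

*In addition:*

* *(d) If a probability measure satisfies $I(\mu f)\le C\mu I(f)+\beta\,\mu|\nabla f|$ for all Lipschitz $f:E\to(0,1)$, then it satisfies $\mathrm{Iso}(\beta)$.*
* *(e) $\mathrm{Iso}(\beta)$ is preserved by weak limits.*

*Proof.* Let $f^*$ be nondecreasing, with $f^*(N)$ distributed as $f$ under $\mu$. Put $f_r(x)=\inf_{d(x,y)<r}f(y)$. Applying $\mathrm{Iso}(b)$ to sublevel sets shows that $f_r$ is stochastically dominated by $f^*(N-r/b)$. Since $f_r\ge f-r\,\mathrm{Lip}(f)$, the function $f^*$ is Lipschitz. For nondecreasing $\Psi\in C^1$,
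$$\mathbb E\big[\Psi(f^*(N))-\Psi(f^*(N-r/b))\big]\le\mu\big(\Psi(f)-\Psi(f_r)\big).$$
Dividing by $r$ and letting $r\to0$ gives
$$\mathbb E[\Psi'(f^*(N))\,(f^*)'(N)]\le b\,\mu(\Psi'(f)|\nabla f|).$$
Here $\Psi'$ is any nonnegative continuous function, and $(f^*)'(N)$ is a.s. a function of $f^*(N)$. Conditional Jensen therefore gives $\|(f^*)'(N)\|_q\le b\|\nabla f\|_{L^q(\mu)}$.

Thus (a), (b) and the first part of (c) follow from the one-dimensional Gaussian $L^q$-Poincaré, Bobkov and log-Sobolev inequalities. The second part of (c) follows from the first by the Otto–Villani theorem, valid on Polish metric spaces [GL].

For (d), the inequality extends to $f:E\to[0,1]$ by using $\varepsilon+(1-2\varepsilon)f$. Let $g(r)=\mu(A^r)$ be differentiable at $r>0$. Test with the piecewise linear function of $d(\cdot,A)$ that falls from $1$ at $r$ to $0$ at $r+\varepsilon$. Letting $\varepsilon\to0$ gives $I(g(r))\le\beta g'(r)$. So the nondecreasing function $\Phi^{-1}\circ g$ has derivative at least $1/\beta$ a.e. where it is finite. Integrate.

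Part (e) follows from the portmanteau theorem. ∎

**Lemma 6.** *Let $\ell(Q)\le a$, $\delta=a\,d(x,y)$, $1<q<\infty$, and let $f$ be bounded and Borel.*

* *(a) $|Qf(y)|\le e^{(p-1)\delta^2/2}\|f\|_{L^q(Q_x)}$.*
* *(b) $H(\eta|Q_x)\le2H(\eta|Q_y)+\delta^2$ for every probability measure $\eta$.*
* *(c) $|\nabla Qf|(x)\le a\|N\|_p\|f\|_{L^q(Q_x)}$.*
* *(d) $|\nabla Qf|(x)\le a\sqrt{2H(fQ_x|Q_x)}$ if $f\ge0$ and $Qf(x)=1$.*
* *(e) If every $Q_x$ satisfies $\mathrm{Iso}(\beta)$, then $k_\infty(Q)\le a\beta$.*

*Proof.* For Borel $A$ we have $\Theta_{-\delta}(Q_x(A))\le Q_y(A)\le\Theta_\delta(Q_x(A))$. Let $f^*$ be nondecreasing, with $f^*(N)$ distributed as $f$ under $Q_x$. Integrating over the level sets of $f$ gives
$$\mathbb Ef^*(N-\delta)\le Qf(y)\le\mathbb Ef^*(N+\delta)=\mathbb E\big[f^*(N)e^{\delta N-\delta^2/2}\big].\tag{2}$$
Hölder's inequality gives (a).

By (a) with $q=2$, the density $D=dQ_y/dQ_x$ exists and $Q_y(D)=Q_x(D^2)\le e^{\delta^2}$. Now $H(\eta|Q_x)=H(\eta|Q_y)+\eta(\log D)$ and $\eta(\log D)\le H(\eta|Q_y)+\log Q_y(D)$. This gives (b).

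Letting $y\to x$ in (2) gives $|\nabla Qf|(x)\le a\,\mathbb E[Nf^*(N)]$. Hölder's inequality gives (c), and the entropy inequality with $\mathbb Ee^{sN}=e^{s^2/2}$ gives (d).

For (e), we have $Q_y(A)\le\Theta_\delta(Q_x(A))\le Q_x(A^{\beta\delta})$ for all $A$. By Strassen's theorem, $W_\infty(Q_x,Q_y)\le\beta\delta$. ∎

## 3. Proof of Theorem 3

For $n\ge1$, let $G_q(n)$ be the least constant such that
$$|\nabla P^nf|\le G_q(n)\,(P^n|f|^q)^{1/q}$$
for all bounded Borel $f$. Define $G_\infty(n)$ in the same way, with $\sup|f|$ on the right. By Jensen's inequality, $G_q(n)$ is nonincreasing in both $q$ and $n$.

If $1<r<q<\infty$ and $G_r(n)<\infty$, then
$$G_q(n)\le2\,G_\infty(n)^{1-r/q}\,G_r(n)^{r/q}.\tag{3}$$
Indeed, suppose $P^n|f|^q(x)\le1$. Splitting $f$ according to whether $|f|\le s$ gives $|\nabla P^nf|(x)\le sG_\infty(n)+s^{1-q/r}G_r(n)$. Choose $s$ to balance the two terms.

Throughout, $(X_j)$ is the chain started at $x$.

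### Step 1. Contraction for a finite exponent

This step needs less than regularity.

**Proposition 7.** *Let $1<r<q<\infty$. Suppose $G_r(1)\le a$, and suppose that for all $x$ and all bounded Lipschitz $f$,*
$$\|f-Pf(x)\|_{L^q(P_x)}\le b\,\|\nabla f\|_{L^q(P_x)}.\tag{4}$$
*If (1) holds, then $G_\infty(n)\le C\rho^n$ and $k_p(P^n)\le C\rho^{(1-r/q)n}$, where $C=C(a,b,r,q,C_0,\rho)$.*

*Proof.* Let $|f|\le1$. Then $\mathrm{Lip}(Pf)\le a$, so $G_\infty(n+1)\le a\,k_1(P^n)$.

Next put $g=P^nf$ and $\tau=\tau(P^n)$. Subdividing a geodesic gives $|g(x)-g(y)|\le\tau(1+d(x,y))$. Hence $\tilde g=\inf_y[g(y)+\tau d(\cdot,y)]$ is $\tau$-Lipschitz and $0\le g-\tilde g\le\tau$. By (4),
$$|\nabla Pg|(x)\le a\,\|g-P\tilde g(x)\|_{L^q(P_x)}\le a(1+b)\tau .$$
So either alternative in (1) gives $G_\infty(n)\le C\rho^n$. By (3), $G_q(n)\le C\rho^{(1-r/q)n}$.

We now prove a Poincaré inequality for $P^n_x$, uniformly in $n$ and $x$. Fix a bounded Lipschitz $f$ and put
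$$D_j=\|f(X_n)-P^jf(X_{n-j})\|_q,\qquad1\le j\le n.$$
By (4), $D_1\le b\|\nabla f\|_{L^q(P^n_x)}$. For every $z$,
$$|\nabla P^jf|(z)\le G_q(j)\,\|f-P^jf(z)\|_{L^q(P^j_z)}.$$
Apply (4) to $P^jf$, conditionally on $X_{n-j-1}$. The triangle inequality gives
$$D_{j+1}\le D_j+b\,\big\||\nabla P^jf|(X_{n-j})\big\|_q\le(1+bG_q(j))\,D_j .$$
The product $\Pi=\prod_{j\ge1}(1+bG_q(j))$ converges. Therefore
$$|\nabla P^nf|(x)\le G_q(n)D_n\le b\,\Pi\,G_q(n)\,\|\nabla f\|_{L^q(P^n_x)}.$$
Kuwada's duality finishes the proof. ∎

From now on $P$ is $(a,b)$-regular and satisfies (1). By Lemmas 5(a) and 6(c), Proposition 7 applies with $r=3/2$ and $q=2$. Thus
$$G_\infty(n)\le C\rho^n,\qquad k_2(P^n)\le C\rho^{n/4}.\tag{5}$$

### Step 2. Exponential decay of $\ell(P^n)$

We show that a chain conditioned on its endpoint spends an exponentially small fraction of its total entropy on the first step.

Fix $x$, $n$ and $f:E\to[\varepsilon,1-\varepsilon]$. Replacing $f$ by $1-f$ if necessary, assume $m=P^nf(x)\le1/2$. Define
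$$f_j=P^{n-j}f,\qquad\mu_j=P^j_x,\qquad\nu_j=\frac{f_j}{m}\,\mu_j,\qquad Q_j(z,\cdot)=\frac{f_j}{f_{j-1}(z)}\,P_z .$$
Then $\nu_0=\delta_x$ and $\nu_j=\nu_{j-1}Q_j$. The entropies $H_j=H(\nu_j|\mu_j)$ satisfy $H_0=0$, $H_n\le\log(1/m)$, and
$$e_j:=H_j-H_{j-1}=\int H(Q_j(z,\cdot)|P_z)\,\nu_{j-1}(dz)\ge0 .$$

By Lemma 5(c) and the convexity of $W_2^2$, we have $W_2(\nu_i,\nu_{i-1}P)^2\le2b^2e_i$. Telescoping, as in [DGW], gives
$$W_2(\nu_j,\mu_j)\le b\sqrt2\,\sum_{i=1}^jk_2(P^{j-i})\sqrt{e_i}.$$
Put $S_s=\sum_{i\ge s}k_2(P^i)^2$. For $j\ge s$, split the sum at $i=j-s$ and apply Cauchy–Schwarz to each part:
$$W_2(\nu_j,\mu_j)^2\le4b^2\big[S_0(H_j-H_{j-s})+S_sH_{j-s}\big].\tag{6}$$

Conversely, this distance controls the entropy one step later. Let $\Gamma$ be an optimal coupling of $\nu_j$ and $\mu_j$. Joint convexity of entropy and Lemma 6(b) give
$$H_{j+1}\le\int H(Q_{j+1}(z,\cdot)|P_{z'})\,\Gamma(dz,dz')\le2e_{j+1}+a^2W_2(\nu_j,\mu_j)^2.\tag{7}$$

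By (5), we can fix $s$ with $4a^2b^2S_s\le1/2$. Let $B=\max(2,4a^2b^2S_0)$. For $s\le j<n$, inequalities (6) and (7) yield
$$H_{j+1}\le B(H_{j+1}-H_{j-s})+\tfrac12H_{j+1}.$$
Hence $H_{j-s}\le\theta H_{j+1}$, where $\theta=1-1/(2B)$. Iterating,
$$H_1\le\theta^{\lfloor(n-1)/(s+1)\rfloor}\log(1/m).$$

Lemma 6(d), applied to $f_1/m$, gives $|\nabla P^nf|(x)\le am\sqrt{2H_1}$. Also $m\sqrt{2\log(1/m)}\le cI(m)$ on $(0,1/2]$, because $I(m)\sim m\sqrt{2\log(1/m)}$ as $m\to0$. Since $|\nabla\Phi^{-1}(P^nf)|=|\nabla P^nf|/I(P^nf)$, we conclude that
$$\ell(P^n)\le C\rho_\infty^n,\qquad\rho_\infty=\theta^{1/(2s+2)}<1.\tag{8}$$

### Step 3. Isoperimetry and $W_\infty$ contraction

Let $f:E\to(0,1)$ be Lipschitz, and put $J_j=\mathbb E\,I(P^jf(X_{n-j}))$ for $0\le j\le n$. Lemma 5(b), applied conditionally on $X_{n-j-1}$, gives
$$J_{j+1}\le J_j+b\,\mathbb E|\nabla P^jf|(X_{n-j}).$$
For $j\ge1$ we have $|\nabla P^jf|\le\ell(P^j)I(P^jf)$, so $J_{j+1}\le(1+b\,\ell(P^j))J_j$. By (8), the product $\Pi'=\prod_{j\ge1}(1+b\,\ell(P^j))$ converges. Therefore
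$$I(P^nf(x))=J_n\le\Pi'J_1\le\Pi'\big(P^nI(f)(x)+b\,P^n|\nabla f|(x)\big).$$
By Lemma 5(d), every $P^n_x$ satisfies $\mathrm{Iso}(\beta)$ with $\beta=b\Pi'$. Lemma 6(e) then gives
$$k_\infty(P^n)\le\beta\,\ell(P^n).$$
Together with (8), this proves (A).

The measure $P_x$ has a finite first moment, and $W_1(P_x^n,P_x^{n+1})\le k_1(P^n)W_1(\delta_x,P_x)$. So $P^n_x$ converges to a limit, which is independent of $x$ by (A). As $P$ is Feller, this limit is the unique invariant probability measure. Lemma 5(e) completes (C).

### Step 4. No loss of rate for finite $p$

Fix $1<p<\infty$. By (8), choose $j$ with $4p\beta^2\ell(P^j)^2\le1$. Following Wang's Harnack argument [W1], we show that
$$\|P^jf\|_{L^{2q}(P^n_x)}\le3\,\|f\|_{L^q(P^{n+j}_x)}.\tag{9}$$
Suppose the norm on the right is at most $1$. The set $A=\{P^j|f|^q\le2\}$ has $P^n_x(A)\ge1/2$. By Lemma 6(a) and the identity $q(p-1)=p$,
$$|P^jf(y)|^{2q}\le4\exp\big(p\,\ell(P^j)^2d(y,A)^2\big)\le4\exp\Big(\frac{d(y,A)^2}{4\beta^2}\Big).$$
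By $\mathrm{Iso}(\beta)$, the $P^n_x$-integral of the right side is at most $4\,\mathbb Ee^{N^2/4}=4\sqrt2<3^{2q}$. This proves (9).

By (9) and (3),
$$G_q(n+j)\le3\,G_{2q}(n)\le6\sqrt{G_\infty(n)G_q(n)}.$$
By (5), the sequence $g_n=\rho^{-n}G_q(n)$ therefore satisfies $g_{n+j}\le C'\sqrt{g_n}$. Hence $g_n\le\max(C'^2,g_1,\dots,g_j)$ for all $n$, and the initial terms are bounded by Lemma 6(c).

Finally, Lemma 5(a) for $P^n_x$ and Kuwada's duality give $k_p(P^n)\le c_q\beta\,G_q(n)\le C_p\rho^n$. Since $k_1\le k_2$, this proves (B).

**The equivalences.** We have proved $1\Rightarrow3$, and $3\Rightarrow2$ is trivial. Assume 2. Lemma 6(e) gives $k_1(P)\le ab$, so $k_1(P^n)$ decays exponentially by submultiplicativity. Then (5) holds, and $\tau(P^n)\le G_\infty(n)$ gives 1. ∎

## 4. Proofs of Theorem 1 and Corollary 4

**Lemma 8** (after Bakry and Ledoux [BL]). *If $\mathrm{Ric}-\nabla Z\ge-K$ with $K>0$, then $P_t$ is $(a(t),b(t))$-regular, where*
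$$a(t)^2=\frac{2K}{1-e^{-2Kt}},\qquad b(t)^2=\frac{2(e^{2Kt}-1)}{K}.$$

*Proof.* The curvature bound implies non-explosion and $k_\infty(P_t)\le e^{Kt}$, hence $|\nabla P_tf|\le e^{Kt}P_t|\nabla f|$ [W2]. Let $f:M\to[\varepsilon,1-\varepsilon]$ be Lipschitz. Since $I''=-1/I$, Itô's formula gives
$$I(P_tf)-P_tI(f)=\int_0^tP_s\Big(\frac{|\nabla P_{t-s}f|^2}{I(P_{t-s}f)}\Big)ds .$$
By Cauchy–Schwarz, concavity of $I$ and the gradient bound, the integrand is at least $e^{-2Ks}|\nabla P_tf|^2/I(P_tf)$. The left side is at most $I(P_tf)$, so $\ell(P_t)\le a(t)$.

It follows that the integrand is at most $a(t-s)e^{K(t-s)}P_t|\nabla f|$. Since $\int_0^ta(s)e^{Ks}ds=b(t)$, Lemma 5(d) gives $\mathrm{Iso}(b(t))$. ∎

**Proof of Theorem 1.** Apply Theorem 3 to $P_1$, and use $k_\infty(P_s)\le e^K$ for $s\le1$. This gives (A) and (B).

For (C), times $t\le1$ are covered by Lemma 8. For $t\ge1$, apply Theorem 3 to $P_{t/\lfloor t\rfloor}$, which is $(a(1),b(2))$-regular. The unique invariant measure of $P_1$ is invariant for every $P_t$, because the kernels commute.

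Finally, suppose $\mathrm{Ric}-\nabla Z\ge\kappa>0$ outside a compact set of diameter $D$. Then the curvature is bounded below, say by $-K$. Along a unit-speed minimizing geodesic $\gamma$ of length $r$,
$$-\int_0^r(\mathrm{Ric}-\nabla Z)(\dot\gamma,\dot\gamma)\le(K+\kappa)\min(r,D)-\kappa r .$$
By the index lemma, this gives the Riemannian form of (E) used in [W3]. Theorem 2.1(1) there then gives $W_1$ contraction. ∎

We will twice use **Borell's inequality** [B]. If a Borel set $A$ in Wiener space has probability $m$, then $\{\omega+h:\omega\in A,\ \|h\|\le r\}$ has probability at least $\Theta_r(m)$. Here $\|h\|^2=\int|\dot h|^2$.

**Proof of Corollary 4(i).** Gronwall's lemma bounds $k_\infty(P_s)$ for $s\le1$. So it suffices to show that $P_1$ is regular, with constants depending only on $\mathrm{Lip}(F)$ and $\sigma$.

By Gronwall's lemma, adding $h$ to the Brownian path moves $(X_1,V_1)$ by at most $b\|h\|$. Borell's inequality gives $\mathrm{Iso}(b)$.

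To bound $\ell(P_1)$, start $(X,V)$ at $z$ and fix another point $z'$. Let $\xi$ be the cubic with $(\xi,\dot\xi)(0)=z'-z$ and $(\xi,\dot\xi)(1)=0$. Then $(X+\xi,V+\dot\xi)$ solves the equation from $z'$ with noise $B+\int u\,dt$, where
$$u=\sigma^{-1}\big(\ddot\xi+F(X,V)-F(X+\xi,V+\dot\xi)\big),\qquad|u|\le\delta:=a|z-z'| .$$
Extend $u$ to $(1,2]$ by an $\mathcal F_1$-measurable constant vector so that $\int_0^2|u|^2=\delta^2$. Then $Y=-\int_0^2u\cdot dB$ has law $\mathcal N(0,\delta^2)$. For $0\le f\le1$, Girsanov's theorem and the Neyman–Pearson lemma give
$$P_1f(z')=\mathbb E\big[f(X_1,V_1)e^{Y-\delta^2/2}\big]\le\Theta_\delta(P_1f(z)).$$
Thus $\ell(P_1)\le a$. ∎

**Proof of Corollary 4(ii).** Fix $1<r<q<\infty$. The derivative flow has moments of all orders on $[0,1]$, uniformly in the starting point. Hence
$$|\nabla P_sf|\le C(P_s|\nabla f|^r)^{1/r},\qquad s\le1.$$
The Bismut–Elworthy–Li formula [EL] and Hölder's inequality give $G_r(1)<\infty$.

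Now write $f(X_1)-P_1f(x)=\int_0^1(\sigma^\top\nabla P_{1-s}f)(X_s)\cdot dB_s$. The Burkholder inequality, followed by Doob's inequality in $L^{q/r}$, gives
$$\|f(X_1)-P_1f(x)\|_q\le C\Big\|\sup_{s\le1}\mathbb E\big[|\nabla f|^r(X_1)\,\big|\,\mathcal F_s\big]^{1/r}\Big\|_q\le C'\big\||\nabla f|(X_1)\big\|_q .$$
So Proposition 7 applies to $P_1$. The first display handles intermediate times. ∎

## 5. Proof of Theorem 2

By Brownian scaling, assume $K+\kappa=1$. Then $\Lambda=R^2$ and $\kappa=1/\chi$.

We may also assume that $Z$ is smooth. Indeed, mollification preserves (E), the solutions converge pathwise by Gronwall's lemma, and the conclusions pass to weak limits.

Lemma 8, with curvature bound $-1$, gives $\ell(P_1)\le2$. It also shows that $P_t(x,\cdot)$ satisfies $\mathrm{Iso}(\sqrt2e^t)$. Write $L=\Delta+Z\cdot\nabla$.

### 5.1 Decay of $\ell(P_t)$

Put $\eta(r)=Kr$ for $r<R$ and $\eta(r)=-\kappa r$ for $r\ge R$. As in reflection coupling [E], take a concave profile: $\psi(0)=0$ and $\psi'(r)=e^{-\min(r,R)^2/8}$. With $\psi''$ denoting the right derivative,
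$$4\psi''+\eta\psi'=-\kappa r\psi'\le-\lambda\psi.\tag{10}$$

Let $f$ take values in $[\varepsilon,1-\varepsilon]$, and put $u(t,\cdot)=\Phi^{-1}(P_{1+t}f)$. This function is smooth and bounded, $|\nabla u|\le2$, and
$$\partial_tu=Lu-u|\nabla u|^2 .$$
We use a two-point maximum principle, in the manner of [PP]. The key point is that the nonlinear term has a favourable sign at the maximum.

Let $V(x)=\log(1+|x|^2)$, so that $|\nabla V|\le1$ and $\sup LV<\infty$. Put $A(t)=2e^{R^2/8}e^{-\lambda t}$. For $\delta\in(0,1)$ and $\gamma>0$, set
$$w=u(t,x)-u(t,y)-A(t)\psi(|x-y|)-\delta(V(x)+V(y))-\gamma t .$$
Then $w\le0$ when $t=0$ or $x=y$. Suppose $\sup w>0$. The supremum is attained at a point with $t>0$, $r=|x-y|>0$ and $u(t,x)>u(t,y)$.

Complete $e_1=(x-y)/r$ to an orthonormal basis, and put $v=A(t)\psi'(r)e_1$. The first-order conditions are
$$\nabla u(x)=v+\delta\nabla V(x),\qquad\nabla u(y)=v-\delta\nabla V(y).$$
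Take second variations in the directions $(e_1,-e_1)$ (one-sided) and $(e_i,e_i)$, $i\ge2$. Summing them and using (E) and (10),
$$Lu(x)-Lu(y)\le-\lambda A(t)\psi(r)+\delta(LV(x)+LV(y)).$$
The nonlinear terms satisfy
$$-u(x)|\nabla u(x)|^2+u(y)|\nabla u(y)|^2=-(u(x)-u(y))|v|^2+O(\delta)\le O(\delta).$$
Hence $0=\partial_tw\le C_1\delta-\gamma$, with $C_1>0$ independent of $\delta$ and $\gamma$. For $\gamma=2C_1\delta$ this is a contradiction, so $w\le0$. Letting $\delta\to0$ and using $\psi(r)\le r$, we obtain
$$\ell(P_{1+t})\le2e^{R^2/8}e^{-\lambda t}.\tag{11}$$

### 5.2 The isoperimetric constant

Step 3 of Section 3 would now give $W_\infty$ contraction at rate $\lambda$. The following argument gives the smaller prefactor stated in the theorem.

Consider two solutions driven by the paths $\omega$ and $\omega+h$. By (E), the quantity $D=(|X-X'|-R)_+$ satisfies
$$\dot D\le-\kappa D+\sqrt2\,|\dot h|\quad\text{a.e.}\tag{12}$$

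Let $T=\kappa^{-1}\log(16/\sqrt\kappa)$. For Lipschitz $f:\mathbb R^d\to(0,1)$, put $u=\Phi^{-1}(P_{T+1}f)$. By (12), solutions from $y$ and $y'$ with the same noise are within distance $r_T=R+e^{-\kappa T}(|y-y'|-R)_+$ at time $T$. Since $\ell(P_1)\le2$ and $\Theta_{2r_T}$ is concave, Jensen's inequality gives $|u(y)-u(y')|\le2r_T$.

Fix $x$ and $s\ge0$, and view $U=u(X_s)$ as a function on Wiener space. For solutions with the same starting point, (12) gives $D_s\le\|h\|/\sqrt\kappa$. Hence
$$|U(\omega+h)-U(\omega)|\le2R+\|h\|/8 .$$
If $-z$ is a median of $U$, Borell's inequality gives
$$\mathbb P\big(\pm(U+z)>2R+r\big)\le\Phi(-8r),\qquad r>0.\tag{13}$$

Put $m=\mathbb E\Phi(U)$. We claim that
$$I(m)\le e^{c(1+R^2)}\,\mathbb E\varphi(U).\tag{14}$$
By symmetry, assume $z\ge0$.

*Case $z\le8R+4$.* By (13), $\mathbb P(|U|\le10R+5)\ge1/2$. Since $I\le1$, (14) follows.

*Case $z>8R+4$.* Here $m\ge\Phi(-z)/2\ge e^{-2z^2}$. By (13),
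$$\mathbb P(U>-z/2)\le\Phi(-2z)\le\Phi(-z)/4\le m/2 .$$
Since $\varphi(y)\ge|y|\Phi(y)$ for $y<0$, we get $\mathbb E\varphi(U)\ge zm/4$. On the other hand, $I(m)\le m\sqrt{2\log(1/m)}\le2zm$. This proves (14).

Let $t=s+T+1$. Then $m=P_tf(x)$ and $\varphi(U)=I(P_{T+1}f)(X_s)$. By (14) and Lemma 5(b),
$$I(P_tf)\le e^{c(1+R^2)}\big(P_tI(f)+\sqrt2e^{T+1}P_t|\nabla f|\big).$$
By Lemma 5(d), $P_t(x,\cdot)$ satisfies $\mathrm{Iso}(\beta)$ with $\beta=\sqrt2e^{T+1+c(1+R^2)}$. For $t\le T+1$ this holds by Lemma 8. It passes to the invariant measure as in Step 3.

Finally, Lemma 6(e) and (11) give $k_\infty(P_{1+t})\le2\beta e^{R^2/8}e^{-\lambda t}$, while $k_\infty(P_t)\le e$ for $t\le1$. Since $\lambda\le1$ and $T=\chi\log(16\sqrt\chi)$, Theorem 2 follows. ∎

**Remark (other rates).** Section 5.1 works for any piecewise $C^2$ profile $\psi\in C^1$ with $\psi(0)=0$, $0<\inf\psi'\le\psi'\le1$ and $4\psi''+\eta\psi'\le-\lambda\psi$. So every rate certified in $W_1$ by such a reflection-coupling profile also holds in $W_\infty$.

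**Remark (Rényi divergences).** Take $K+\kappa=1$ and $t\ge1$. By (11) and Lemma 6(a), the Rényi divergence of order $p\ge1$ between $P_t(x,\cdot)$ and $P_t(y,\cdot)$ is at most $18p\,e^{R^2/4}e^{-2\lambda t}|x-y|^2$. This gives the quadratic dependence on $|x-y|$ asked for in [LuW].

## 6. Two limits of the theorem

**Some regularity is needed.** For $dX=-\frac14X\,dt+X\,dB$ on $\mathbb R$, we have $k_p(P_t)=\|e^{B_t-3t/4}\|_p=e^{(2p-3)t/4}$. The upper bound comes from synchronous coupling, and it is attained at $y=0$. This semigroup contracts in $W_1$ but not in $W_2$.

**The rate can drop at $p=\infty$.** Let $R>0$ and
$$\phi(u,v)=\max\{0,\min(u/2+v,\,2(v-R))\}.$$
With independent standard normals $\xi_k,\zeta_k$, consider the $(2,1)$-regular chain
$$(U_{k+1},V_{k+1})=(\phi(U_k,V_k)+\xi_{k+1},\ \zeta_{k+1}).$$
Two copies with the same noise merge one step after any time at which $\zeta_k\le R$. Hence $\tau(P^n)\le2\Phi(-R)^{n-1}$, and Theorem 3(B) gives $k_p(P^n)\le C_p\Phi(-R)^n$ for all finite $p$. We show that nevertheless $k_\infty(P^n)\ge2^{-n}$.

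Start at $z$, and define the linear recursion $\bar U_1=U_1$, $\bar U_{k+1}=\bar U_k/2+\zeta_k+\xi_{k+1}$. Then $\bar U_n$ has law $\mathcal N(2^{1-n}\phi(z),\sigma_n^2)$, where $1=\sigma_1^2<\sigma_2^2<\dots<8/3$.

Since $\phi(u,v)\le\max(0,u/2+v)$, the variable $U_n$ is at most the maximum of $\bar U_n$ and finitely many centred Gaussians of smaller variance.

Conversely, condition on $\bar U_n>s$ and let $s\to\infty$. For $k<n$, the pair $(\bar U_k,\zeta_k)/s$ tends in probability to $2^{k-n}\sigma_n^{-2}(\sigma_k^2,2)$. So, with probability tending to one, $0<\bar U_k/2+\zeta_k<2(\zeta_k-R)$ for all $k<n$. On that event $U_n=\bar U_n$.

Thus $\mathbb P_z(U_n>s)\sim\mathbb P_z(\bar U_n>s)$ as $s\to\infty$. Comparing these Gaussian tails for two starting points gives
$$W_\infty(P^n_z,P^n_{z'})\ge2^{1-n}|\phi(z)-\phi(z')|.$$
Since $\mathrm{Lip}(\phi)=2$, the claim follows.

## References

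[B] C. Borell, The Brunn–Minkowski inequality in Gauss space, *Invent. Math.* 30 (1975).

[BGL] D. Bakry, I. Gentil, M. Ledoux, On Harnack inequalities and optimal transportation, *Ann. Sc. Norm. Super. Pisa* 14 (2015).

[BL] D. Bakry, M. Ledoux, Lévy–Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, *Invent. Math.* 123 (1996).

[DGW] H. Djellout, A. Guillin, L. Wu, Transportation cost-information inequalities and applications to random dynamical systems and diffusions, *Ann. Probab.* 32 (2004).

[E] A. Eberle, Reflection couplings and contraction rates for diffusions, *Probab. Theory Related Fields* 166 (2016).

[EL] K. D. Elworthy, X.-M. Li, Formulae for the derivatives of heat semigroups, *J. Funct. Anal.* 125 (1994).

[GL] N. Gigli, M. Ledoux, From log Sobolev to Talagrand: a quick proof, *Discrete Contin. Dyn. Syst.* 33 (2013).

[K] K. Kuwada, Duality on gradient estimates and Wasserstein controls, *J. Funct. Anal.* 258 (2010); Gradient estimate for Markov kernels, Wasserstein control and Hopf–Lax formula, *RIMS Kôkyûroku Bessatsu* B43 (2013).

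[LuW] J. Lu, Y. Wang, Long-time reverse transportation inequalities for non-globally-dissipative Langevin dynamics, arXiv:2512.18598.

[LuoW] D. Luo, J. Wang, Exponential convergence in $L^p$-Wasserstein distance for diffusion processes without uniformly dissipative drift, *Math. Nachr.* 289 (2016).

[M1] P. Monmarché, Wasserstein contraction and Poincaré inequalities for elliptic diffusions with high diffusivity, *Ann. H. Lebesgue* 6 (2023).

[M2] P. Monmarché, Long-time $L^p$ Wasserstein contraction for diffusion processes without global dissipativity, arXiv:2603.00773.

[P] Projected stochastic gradient Langevin dynamics for constrained sampling on non-convex domains, arXiv:2612.11298.

[PP] A. Porretta, E. Priola, Global Lipschitz regularizing effects for linear and nonlinear parabolic equations, *J. Math. Pures Appl.* 100 (2013).

[RS] M.-K. von Renesse, K.-T. Sturm, Transport inequalities, gradient estimates, entropy and Ricci curvature, *Comm. Pure Appl. Math.* 58 (2005).

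[S] K. Schuh, Global contractivity for Langevin dynamics with distribution-dependent forces and uniform in time propagation of chaos, arXiv:2206.03082.

[W1] F.-Y. Wang, Logarithmic Sobolev inequalities on noncompact Riemannian manifolds, *Probab. Theory Related Fields* 109 (1997).

[W2] F.-Y. Wang, *Analysis for Diffusion Processes on Riemannian Manifolds*, World Scientific, 2014.

[W3] F.-Y. Wang, Exponential contraction in Wasserstein distances for diffusion semigroups with negative curvature, *Potential Anal.* 53 (2020); arXiv:1603.05749.

[Wu] D. Wu, Wasserstein contraction of stochastic systems on manifolds: a differential approach, arXiv:2610.03264.
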